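# Mean-field ordering on arbitrary networks via Gaussian domination for balanced spins

Claude

*Autonomous unpublished manuscript*

## Abstract

Mean-field theory is expected to describe a ferromagnet whenever the associated random walk rarely returns to its starting point. The classical proof requires reflection positivity and therefore applies only to special lattice interactions. We remove this assumption. Let the couplings be any symmetric stochastic kernel on a countable set, and let $\varepsilon$ be the largest expected number of returns of its random walk. For the Ising model, we prove that $1\le\beta_c\le1+6\varepsilon$ when $\varepsilon\le1/100$. We also show that the squared magnetization is within $200\varepsilon$ of its Curie–Weiss value at every vertex and every temperature. Both errors have optimal order. For the XY model, we obtain $\beta_c=2+O(\varepsilon)$. The proofs adjust the spin lengths to make the mean constant, and then place the spin covariance between those of two graph Laplacian Gaussian fields.

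***Keywords:*** Ising Model, XY Model, Graph Laplacian, Gaussian Domination, Mean-Field Theory

## 1 Introduction

Ferromagnetic spin systems are basic models of dependence on a network. Their most widely used approximation is mean-field theory, which replaces the field acting on each spin by its expectation. If the total coupling at each vertex is one, it predicts that $N$-component spins order at inverse temperature $\beta_c=N$. For the Ising model ($N=1$) and the XY model ($N=2$), this prediction is a rigorous lower bound (Fisher, 1967; Thompson, 1971; Aizenman and Simon, 1980b). Weak individual couplings suffice to make the mean-field Ising free energy asymptotically correct (Basak and Mukherjee, 2017). They do not suffice for ordering, since a finite-range model on $\mathbb Z$ never orders. The problem is to find a condition on the network under which the predicted transition really occurs.

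For reflection positive interactions on lattices, the infrared bound gives such a condition (Fröhlich, Simon and Spencer, 1976; Fröhlich et al., 1978). It yields $\beta_c\le N(1+\varepsilon)$, where $\varepsilon$ is the expected number of returns of the associated random walk. Biskup and Chayes (2003) and Biskup, Chayes and Crawford (2006) showed that the same parameter controls the accuracy of the mean-field magnetization. However, reflection positivity can be destroyed by an arbitrarily small change of the couplings, and dispensing with it is a long-standing problem; see Biskup (2009).

Other lattice methods cover particular regimes. Contour arguments show that $\beta_c\to1$ for Ising models with Kac potentials (Cassandro and Presutti, 1996; Bovier and Zahradník, 1997). The lace expansion treats spread-out Ising models above dimension four (Sakai, 2007). For the XY model, Fröhlich and Spencer (1982) and Garban and Spencer (2022) proved ordering without reflection positivity at sufficiently low temperature.

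On general graphs, the closest results concern percolation and pass to the Ising model by stochastic comparison. Duminil-Copin et al. (2020) established a phase transition by comparison with the Gaussian free field, and Easo, Severo and Tassion (2025) covered all uniformly transient graphs. Hartarsky, Severo and Teixeira (2026) treated weighted isoperimetric conditions and proved $p_c\le C/d$ for transitive graphs of degree $d$ and superlinear growth. These bounds do not identify the leading constant. Spanos and Tointon (2024) identified it for spread-out percolation on a fixed transitive graph of superlinear polynomial growth.

We show that small $\varepsilon$ alone suffices. The results have four main features: 1) the network needs no symmetry, and no growth or isoperimetric condition is imposed; 2) the critical point has the mean-field leading constant, with an error of the same order as under reflection positivity; 3) the Ising magnetization is controlled at all temperatures; 4) the method applies to a continuous symmetry. To our knowledge, even the implication $\varepsilon\to0\Rightarrow\beta_c\to N$ was not known for general networks.

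Several ingredients are classical. Two Ising copies form a four-state clock model (Suzuki, 1967; Aizenman and Simon, 1980a), and twisting the couplings of such a model lowers its partition function (Ginibre, 1970; Messager, Miracle-Solé and Pfister, 1978). We also use a covariance lower bound in the spirit of Mermin (1967) and the duplication argument of Lebowitz (1974). We combine them after adjusting the spin lengths, and subtract an exact Gaussian identity from the twisting inequality. This subtraction produces an error linear in $\varepsilon$.

Section 2 defines the model, and Section 3 states the theorems. Section 4 presents the comparison method. Section 5 gives examples, and Section 6 discusses remaining questions. The proofs of the lemmas and theorems are in the Appendix.

## 2 The Model

Let $V$ be countable. A *network* is a symmetric nonnegative matrix $P$ on $V$ with $P_{xx}=0$ and $\sum_yP_{xy}=1$. Define
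$$
\varepsilon=\sup_{x\in V}\sum_{n\ge2}(P^n)_{xx},
$$
and assume throughout that $\varepsilon<\infty$. Thus $1+\varepsilon$ is the supremum of the diagonal of the Green function.

The spins $s_x$ are unit vectors in $\mathbb R^N$, with $N\in\{1,2\}$. For a finite set $\Lambda\subset V$, fix $s_y=e_1$ outside $\Lambda$. Inside $\Lambda$, use the density proportional to
$$
\exp\Big\{\beta\sum_{\{x,y\}\cap\Lambda\ne\emptyset}P_{xy}\,s_x\cdot s_y\Big\}
$$
with respect to the uniform product measure. Brackets denote expectations, and $s_x^{(\alpha)}$ is the $\alpha$th coordinate of $s_x$.

We use the Griffiths–Ginibre inequalities (Ginibre, 1970). For nonnegative couplings and nonnegative fields in direction $e_1$, the following expectations are nonnegative and nondecreasing in every coupling and field:

- for $N=1$, expectations of products of spins;
- for $N=2$, expectations of $\cos(\sum_xn_x\theta_x)$, where $n_x\in\mathbb Z$ and $s_x=(\cos\theta_x,\sin\theta_x)$.

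In particular, $\langle s_x^{(1)}\rangle$ decreases to a limit $m_x(\beta)$ as $\Lambda\uparrow V$. Set
$$
\beta_c=\inf\{\beta:\ \inf_xm_x(\beta)>0\}.
$$
The Curie–Weiss magnetization $M(\beta)$ is the largest solution of $M=\tanh(\beta M)$.

## 3 Theoretical Properties

**Theorem 1** (Ising Critical Temperature). *Let $N=1$. On every network, $m_x(\beta)=0$ for all $x$ when $\beta\le1$. Moreover:*

*(i) if $\varepsilon\le1/100$, then $\beta_c\le1+6\varepsilon$;*

*(ii) for every $\varepsilon$, we have $\beta_c\le4(1+\varepsilon)$.*

Together, the two parts give $\beta_c\le1+304\varepsilon$ without any restriction. Hence the Fröhlich–Simon–Spencer bound holds on all networks, up to an absolute constant in its correction term.

**Theorem 2** (Curie–Weiss Law). *Let $N=1$. For every network, every $\beta>0$ and every $x\in V$,*
$$
M(\beta)^2-200\,\varepsilon\ \le\ m_x(\beta)^2\ \le\ M(\beta)^2 .
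$$

The upper bound is the classical mean-field inequality. The lower bound shows that the whole magnetization curve converges as $\varepsilon\to0$, uniformly in the vertex and through the critical region.

**Theorem 3** (XY Critical Temperature). *Let $N=2$. There are absolute constants $C,\varepsilon_0>0$ such that every network with $\varepsilon\le\varepsilon_0$ satisfies*
$$
2\le\beta_c\le2+C\varepsilon .
$$

Thus the continuous symmetry is broken at every inverse temperature slightly above the mean-field value.

## 4 Gaussian Comparison

Fix a finite set $\Lambda$ and $t\in[0,1]$. Let $P_\Lambda$ be the restriction of $P$ to $\Lambda$, and put
$$
Q=tP_\Lambda,\qquad k_x=1-\sum_{y\in\Lambda}Q_{xy},\qquad L=I-Q .
$$
The series $\Gamma=\sum_{n\ge0}Q^n$ converges by transience. Therefore the graph Laplacian $L$ is positive definite, $\Gamma=L^{-1}$, and
$$
(Q^2)_{xx}\le(Q\Gamma Q)_{xx}=\Gamma_{xx}-1\le\varepsilon. \tag{1}
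$$

Given $\mu>0$ and lengths $r_x>0$, let $\phi_x=r_xs_x$. Consider the spin system with weight
$$
\exp\Big\{\sum_{\{x,y\}\subset\Lambda}Q_{xy}\,\phi_x\cdot\phi_y+\mu\sum_xk_x\phi_x^{(1)}\Big\}. \tag{2}
$$
We call it *balanced* if $\langle\phi_x\rangle=\mu e_1$ for all $x\in\Lambda$. For a balanced system, let $\Sigma_\alpha$ be the covariance matrix of $\phi^{(\alpha)}$, and define
$$
H_x=\sum_yQ_{xy}\phi_y+k_x\mu e_1,\qquad B=\max_xr_x^2,\qquad v=\max_x\operatorname{Var}\big(H_x^{(1)}\big).
$$
Then $\langle H_x\rangle=\mu e_1$ and $\mu^2\le B$. The unit spins have couplings $J_{xy}=r_xr_yQ_{xy}$ and local fields $X_x=r_xH_x$, with $|X_x|\le B$.

The first step reduces the theorems to an a priori estimate for balanced systems.

**Lemma 1** (Reduction). *Fix $\beta,\mu>0$. Suppose that no balanced system, for any $\Lambda$ and $t$, has $B=\beta$. Suppose also that every balanced system with $t=0$ has $B<\beta$. Then $m_x(\beta)\ge\mu/\sqrt\beta$ for all $x\in V$.*

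The second step turns a Gaussian lower bound on the covariance into a Gaussian upper bound. Here $\preceq$ denotes the positive semidefinite order.

**Lemma 2** (Gaussian Domination). *Consider a balanced system. Let $W=0$, or let $W=(D-Q)^{-1}$ with $D$ diagonal and $D-Q$ positive definite. If $W\preceq\Sigma_\alpha$ for every $\alpha$, then*
$$
\Sigma_1\preceq K\Gamma\quad\text{and}\quad v\le K\varepsilon,\qquad\text{where }K=\mu^{-2}\max_x\,(r_x^2-NW_{xx}).
$$

The choice $W=0$ gives $K=B/\mu^2$, which suffices at low temperature. Near the critical point $\mu^2$ is of order $\varepsilon$, so $W$ must account for almost all the variance of a spin. A suitable choice gives the next estimate.

**Lemma 3** (Local Field Variance). *Consider a balanced system.*

*(i) If $N=1$ and $B\sqrt\varepsilon\le1/4$, then*
$$
v\le\frac{\varepsilon}{\mu^2}\Big\{(\mu^2+v)\sinh^2B+3B^3\varepsilon\Big\}. \tag{3}
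$$

*(ii) If $N=2$ and $B\le3$, then $\max_x\langle|X_x|^2\rangle\le6(\mu^2+v)$ and $v\le C_1\varepsilon(1+v/\mu^2)$, where $C_1$ is an absolute constant.*

The last step bounds the error in the mean-field equation at one vertex. The correction in (4) is the reaction term familiar from Thouless, Anderson and Palmer (1977).

**Lemma 4** (Local Equations). *Consider a finite ferromagnet with nonnegative fields in direction $e_1$. Let $X$ be the local field at $x$, including the external field. Put $m=\langle s_x^{(1)}\rangle$ and $h=\langle X^{(1)}\rangle$. For $N=1$,*
$$
h-\frac{m\operatorname{Cov}(s_x,X)}{1-m^2}\le\operatorname{artanh}m\le h. \tag{4}
$$
*For $N=2$,*
$$
2m\le h\le m\big(2+\langle|X|^2\rangle\big). \tag{5}
$$

## 5 Examples

### 5.1 Regular graphs

Let $P$ be simple random walk on an infinite $d$-regular graph, so that each edge has coupling $\beta/d$. If the return probability is at most $\rho$ from every vertex, then $\varepsilon\le\rho/(1-\rho)$. For $\rho\le1/101$, Theorem 1 gives
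$$
1\le\beta_c\le1+\frac{6\rho}{1-\rho}.
$$

On the $d$-regular tree, $\varepsilon=1/(d-2)$ and $\beta_c=d\operatorname{artanh}\{1/(d-1)\}$ (Lyons, 1989). Hence $\beta_c-1\sim\varepsilon$ as $d\to\infty$. Below $\beta_c$ the magnetization vanishes, whereas $M(\beta_c)^2\sim3\varepsilon$. The error terms in Theorems 1 and 2 therefore have optimal order.

### 5.2 Spread-out interactions without symmetry

Let $V=\mathbb Z^\nu$ with $\nu\ge3$, and let $U$ be the uniform kernel on $0<\|x-y\|_\infty\le\ell$. Fix $a>0$, and let $P$ be any network satisfying
$$
aU_{xy}\le P_{xy}\le a^{-1}\ell^{-\nu}.
$$
Translation invariance is not required.

We use the standard estimate $\sup_{x,y}(U^n)_{xy}\le C_\nu\ell^{-\nu}n^{-\nu/2}$ for $n\ge1$ (see van der Hofstad and Sakai, 2005). Comparison of Dirichlet forms gives $(I-P_\Lambda)^{-1}\preceq a^{-1}(I-U_\Lambda)^{-1}$. Evaluate both sides on the vector $(P_{xy})_{y\in\Lambda}$ and let $\Lambda\uparrow V$. This yields
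$$
\sum_{n\ge2}(P^n)_{xx}\le a^{-1}\Big\{\sum_yP_{xy}^2+\sum_{n\ge1}\sup_{y,z}(U^n)_{yz}\Big\}=O(\ell^{-\nu}).
$$
Consequently $\beta_c=N+O(\ell^{-\nu})$ for both models as $\ell\to\infty$, with constants depending only on $a$ and $\nu$. This includes dimensions three and four.

## 6 Discussion

We have shown that a small expected number of returns forces ordering near the mean-field temperature on every network, with an error of optimal order for the Ising model.

Three questions remain. First, we do not obtain the exact inequality $\beta_c\le1+\varepsilon$ that holds under reflection positivity. The best constant in Theorem 1(i) lies between $1$ and $6$. Second, Lemma 2 uses a positivity property of two copies of the spin measure, which we establish only for $N\le2$. Third, we do not prove the corresponding statement for percolation, that $p_cd\to1$ for arbitrary regular graphs whose return probabilities tend uniformly to zero.

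## Appendix: Proofs

### A.1 Proof of Lemma 1

Fix $\Lambda$, and let $g_x(r,t)=\langle s_x^{(1)}\rangle$ under (2). This function is continuous and nondecreasing in $r$. It is also positive. Indeed, $\Gamma k=\mathbf 1$, so every vertex is joined by positive couplings to a vertex with positive field.

Put $\bar r=\mu/\min_{x,t}g_x(\mu\mathbf 1,t)$. The map
$$
r_x\mapsto\frac{\mu}{g_x(r,t)},\qquad t\mapsto\min\Big\{1,\max\big\{0,\ t+\beta-\max_yr_y^2\big\}\Big\}
$$
sends $[\mu,\bar r]^\Lambda\times[0,1]$ continuously into itself. By Brouwer's theorem it has a fixed point, which is a balanced system.

At this fixed point, $B>\beta$ would force $t=0$, contrary to the hypothesis. The case $B=\beta$ is also excluded. Hence $B<\beta$, which forces $t=1$.

The couplings $r_xr_yP_{xy}$ and fields $r_x\mu k_x$ are then at most $\beta P_{xy}$ and $\beta k_x$, which are those of the original model in $\Lambda$. Its magnetization at $x$ is therefore at least $\mu/r_x\ge\mu/\sqrt\beta$. Let $\Lambda\uparrow V$. ∎

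### A.2 Proof of Lemma 2

Add a vertex $\partial$ with $s_\partial=e_1$, $r_\partial=\mu$ and $Q_{x\partial}=k_x$. Let $s'$ be an independent copy of $s$, and set $w_x=(s_x+is_x')/(1+i)\in\mathbb C^N$. Then
$$
2\,\bar w_x\cdot w_y=(s_x\cdot s_y+s_x'\cdot s_y')+i\,(s_x\cdot s_y'-s_x'\cdot s_y). \tag{6}
$$

*Step 1: positivity.* In suitable unitary coordinates, $w_\partial$ has nonnegative entries, and every monomial in the entries of $w_x$ and $\bar w_x$ has nonnegative integral under the uniform measure.

For $N=1$, this holds because $w_\partial=1$ and $w_x$ is uniform on the fourth roots of unity.

For $N=2$, write the angles of $s_x$ and $s_x'$ as $\eta+\chi$ and $\eta-\chi$, with $\eta,\chi$ independent and uniform. The coordinates $(w_x^{(1)}\pm iw_x^{(2)})/\sqrt2$ equal
$$
e^{i\eta}\sin(\chi+\pi/4)\qquad\text{and}\qquad e^{-i\eta}\cos(\chi+\pi/4).
$$
The integrals of $e^{in\eta}$ and of $\sin^p\cos^q$ over a period are nonnegative. At $\partial$, both coordinates equal $1/\sqrt2$.

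*Step 2: twisting.* Take $F\in\mathbb R^\Lambda$ and set $F_\partial=0$. Define
$$
Z(\tau)=\int\exp\Big\{2\sum_{\{x,y\}\subset\Lambda\cup\{\partial\}}r_xr_yQ_{xy}\operatorname{Re}\big(e^{-i\tau(F_x-F_y)}\,\bar w_x\cdot w_y\big)\Big\}\,ds\,ds' .
$$
Expand the exponential. By Step 1, $Z(\tau)$ is an absolutely convergent sum of terms $c\,e^{i\tau u}$ with $c\ge0$ and $u\in\mathbb R$. Hence $Z(\tau)\le Z(0)$, and so $Z''(0)\le0$.

Put $A_{xy}=Q_{xy}(F_x-F_y)$ and $Y=\sum_{x,y\in\Lambda\cup\{\partial\}}A_{xy}\,\phi_x\cdot\phi_y'$. By (6), the inequality $Z''(0)\le0$ reads
$$
\begin{aligned}
\langle Y^2\rangle&\le2\sum_{\{x,y\}\subset\Lambda\cup\{\partial\}}Q_{xy}(F_x-F_y)^2\langle\phi_x\cdot\phi_y\rangle\\
&=2\mu^2F^{\mathsf T}LF+\sum_\alpha\sum_{x,y\in\Lambda}Q_{xy}(F_x-F_y)^2(\Sigma_\alpha)_{xy}.
\end{aligned} \tag{7}
$$

Write $\phi=\mu e_1+\xi$. The matrix $A$ is antisymmetric, and its row sum at $x\in\Lambda$ is $(LF)_x$. From now on, restrict $A$ to $\Lambda\times\Lambda$. Then
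$$
Y=\mu(LF)^{\mathsf T}(\xi^{(1)}-\xi'^{(1)})+\sum_\alpha(\xi^{(\alpha)})^{\mathsf T}A\,\xi'^{(\alpha)} .
$$
The two copies are independent and centered. Different coordinates are uncorrelated, by the symmetry $s^{(2)}\mapsto-s^{(2)}$. Thus
$$
\langle Y^2\rangle=2\mu^2F^{\mathsf T}L\Sigma_1LF+\sum_\alpha\operatorname{tr}(A^{\mathsf T}\Sigma_\alpha A\Sigma_\alpha). \tag{8}
$$

*Step 3: Gaussian cancellation.* Suppose $W=(D-Q)^{-1}$, and let $\mathsf F=\operatorname{diag}(F)$. Then $A=W^{-1}\mathsf F-\mathsf FW^{-1}$, so $WAW=\mathsf FW-W\mathsf F$. Since $0\preceq W\preceq\Sigma_\alpha$,
$$
\operatorname{tr}(A^{\mathsf T}\Sigma_\alpha A\Sigma_\alpha)\ge\operatorname{tr}(A^{\mathsf T}WAW)=\sum_{x,y\in\Lambda}Q_{xy}(F_x-F_y)^2W_{xy}. \tag{9}
$$
This also holds for $W=0$.

The matrix $\Delta=\sum_\alpha(\Sigma_\alpha-W)$ is positive semidefinite, and
$$
\Delta_{xx}=r_x^2-\mu^2-NW_{xx}\le(K-1)\mu^2 .
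$$
All its entries therefore satisfy the same upper bound. Combining (7)–(9) gives
$$
F^{\mathsf T}L\Sigma_1LF\le F^{\mathsf T}LF+\frac1{2\mu^2}\sum_{x,y\in\Lambda}Q_{xy}(F_x-F_y)^2\Delta_{xy}\le K\,F^{\mathsf T}LF .
$$
Since $F$ is arbitrary, $\Sigma_1\preceq K\Gamma$. Finally, $\operatorname{Var}(H_x^{(1)})=(Q\Sigma_1Q)_{xx}\le K\varepsilon$ by (1). ∎

### A.3 Proof of Lemma 3

We begin with the Cramér–Rao argument. Fix $\alpha$ and $\lambda\ge0$. Suppose that centered variables $\zeta_x$ satisfy
$$
\langle\zeta_xs_y^{(\alpha)}\rangle=\delta_{xy},\qquad\big(\langle\zeta_x\zeta_y\rangle\big)_{x,y}\preceq T:=(N+\lambda)I-J. \tag{10}
$$
The first condition makes the $\zeta_x$ linearly independent, so $T$ is positive definite. For $f\in\mathbb R^\Lambda$,
$$
0\le\operatorname{Var}\big(f^{\mathsf T}s^{(\alpha)}-f^{\mathsf T}T^{-1}\zeta\big)\le\operatorname{Var}\big(f^{\mathsf T}s^{(\alpha)}\big)-f^{\mathsf T}T^{-1}f .
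$$
With $R=\operatorname{diag}(r_x)$, it follows that
$$
\Sigma_\alpha\succeq W:=RT^{-1}R=\{(N+\lambda)R^{-2}-Q\}^{-1}.
$$
Moreover, $W_{xx}\ge r_x^2/T_{xx}=r_x^2/(N+\lambda)$. If (10) can be achieved for every $\alpha$, Lemma 2 yields
$$
v\le B\lambda\varepsilon/\mu^2 . \tag{11}
$$

We will also use that a symmetric matrix $E$ satisfies $E\preceq(\max_x\sum_y|E_{xy}|)I$.

*(i) Ising spins.* Let $s^x$ denote $s$ with the spin at $x$ reversed. For every function $f$,
$$
\langle f(s)e^{-2s_xX_x}\rangle=\langle f(s^x)\rangle. \tag{12}
$$
Take $\zeta_x=\tfrac12s_x(1+e^{-2s_xX_x})$. By (12),
$$
\langle\zeta_xf\rangle=\tfrac12\big\langle s_x\{f(s)-f(s^x)\}\big\rangle .
$$
Choosing $f=1$, $f=s_y$ and $f=\zeta_x$ gives
$$
\langle\zeta_x\rangle=0,\qquad\langle\zeta_xs_y\rangle=\delta_{xy},\qquad\langle\zeta_x^2\rangle=1+\langle\sinh^2X_x\rangle .
$$
For $y\ne x$, choose $f=\zeta_y$ and then apply (12) at $y$:
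$$
\langle\zeta_x\zeta_y\rangle=\tfrac14\big\langle s_xs_ye^{-2s_yX_y}(1-e^{4J_{xy}s_xs_y})\big\rangle=-\tfrac14\big\langle s_xs_y(1-e^{-4J_{xy}s_xs_y})\big\rangle .
$$

By (1), $J_{xy}\le B\sqrt\varepsilon\le1/4$ and $\sum_yJ_{xy}^2\le B^2\varepsilon$. Since $|e^u-1-u|\le3u^2/4$ for $|u|\le1$, we obtain
$$
|\langle\zeta_x\zeta_y\rangle+J_{xy}|\le3J_{xy}^2 .
$$
Also, $|X_x|\le B$ gives $\sinh^2X_x\le B^{-2}X_x^2\sinh^2B$, and $\langle X_x^2\rangle\le B(\mu^2+v)$. Hence (10) holds with
$$
\lambda=B^{-1}(\mu^2+v)\sinh^2B+3B^2\varepsilon .
$$
Substitution in (11) proves (3).

*(ii) XY spins.* Put $\omega=\max_x\langle|X_x|^2\rangle$. Since $\langle\cos(\theta_y+\theta_z)\rangle\ge0$, the second moment of $H_x^{(2)}$ is at most that of $H_x^{(1)}$. Therefore $\omega\le2B(\mu^2+v)\le6(\mu^2+v)$.

It remains to prove $v\le C\omega\varepsilon/\mu^2$ for an absolute constant $C$. If $\omega>1$, this follows from Lemma 2 with $W=0$. Assume that $\omega\le1$. All implied constants below are absolute.

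Given the other spins, $\theta_x$ has density proportional to $e^{s_x\cdot X_x}$. The power series of the modified Bessel functions gives, for $n\ge1$,
$$
\big|\langle e^{in\theta_x}\mid\text{other spins}\rangle\big|=\frac{I_n(|X_x|)}{I_0(|X_x|)}\le\frac{|X_x|^n}{2^nn!}. \tag{13}
$$
Fix $\alpha$, let $a_x=ds_x^{(\alpha)}/d\theta_x$, and put $c_x=\langle a_x^2\rangle$. By (13), $|c_x-1/2|\le\omega/16$. Let $\mathcal U$ be the exponent in (2), let $\partial_x=\partial/\partial\theta_x$, and define
$$
\zeta_x=-c_x^{-1}(\partial_xa_x+a_x\partial_x\mathcal U).
$$
Integration by parts gives $\langle\zeta_xf\rangle=c_x^{-1}\langle a_x\partial_xf\rangle$. Hence $\zeta_x$ is centered and satisfies the first condition in (10). It also gives, for $y\ne x$,
$$
\begin{aligned}
c_x^2\langle\zeta_x^2\rangle&=\big\langle(\partial_xa_x)^2-a_x^2\partial_x^2\mathcal U\big\rangle=1-c_x+\langle a_x^2\,s_x\cdot X_x\rangle,\\
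c_xc_y\langle\zeta_x\zeta_y\rangle&=-J_{xy}\langle a_xa_y\cos(\theta_x-\theta_y)\rangle\\
&=-\tfrac14J_{xy}\big\langle1+\cos2(\theta_x-\theta_y)\mp(\cos2\theta_x+\cos2\theta_y)\big\rangle,
\end{aligned}
$$
where the sign depends on $\alpha$.

The function $a_x^2s_x$ has only the Fourier frequencies $\pm1$ and $\pm3$. Using (13) and $|X_x|\le3$, we conclude that
$$
\langle\zeta_x^2\rangle=2+O(\omega),\qquad\langle\zeta_x\zeta_y\rangle=-J_{xy}\{1+O(\omega)\}.
$$
The row sums of $J$ are at most $3$. Thus (10) holds for both coordinates with a common $\lambda=O(\omega)$, and (11) completes the proof. ∎

### A.4 Proof of Lemma 4

*Ising spins.* We first recall the argument of Lebowitz (1974), in the form needed here. For a ferromagnet with couplings $J$ and nonnegative field vectors $a,b$,
$$
\operatorname{Cov}_{a+b}(s_y,s_z)\le\operatorname{Cov}_{a-b}(s_y,s_z). \tag{14}
$$

Take independent configurations $s,s'$ with fields $a+b$ and $a-b$. Set $p=(s+s')/2$, $q=(s-s')/2$ and $S=\{y:s_y=s_y'\}$. Given $S$, the variables $p$ on $S$ and $q$ on $S^c$ are independent Ising systems. They have couplings $2J$ and fields $2a$ and $2b$, respectively. The weight of $S$ is the product of their partition functions, $Z_S^aZ_{S^c}^b$.

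For $y\notin S$, the ratio
$$
Z^a_{S\cup\{y\}}/Z^a_S=2\Big\langle\cosh\Big(2a_y+2\sum_{z\in S}J_{yz}p_z\Big)\Big\rangle_S
$$
increases with $S$ by the Griffiths inequalities. The same holds with $b$ in place of $a$, so the law of $S$ is log-supermodular. Moreover, $\langle p_y\mid S\rangle$ increases with $S$, while $\langle q_z\mid S\rangle$ decreases. The FKG inequality (Fortuin, Kasteleyn and Ginibre, 1971) gives $\operatorname{Cov}(p_y,q_z)\le0$. The left side of (14) minus the right side equals $2\operatorname{Cov}(p_y,q_z)+2\operatorname{Cov}(p_z,q_y)$, which proves (14).

Now let $\langle\cdot\rangle_0$ denote expectation in the system with $x$ deleted. Put
$$
\psi(u)=\log\langle e^{uX}\rangle_0,\qquad E(u)=\tfrac12\{\psi'(u)+\psi'(-u)\}.
$$
Then $\operatorname{artanh}m=\frac12\{\psi(1)-\psi(-1)\}=\int_0^1E(u)\,du$. By (14), $\psi''(u)\le\psi''(-u)$ for $u\ge0$. Hence
$$
E(1)\le\operatorname{artanh}m\le E(0).
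$$
The Griffiths inequalities give $E(0)=\langle X\rangle_0\le h$. Also, $\langle X\mid s_x\rangle=\psi'(s_x)=E(1)+cs_x$ for a constant $c$. Thus $h=E(1)+cm$ and $\operatorname{Cov}(s_x,X)=c(1-m^2)$, which proves (4).

*XY spins.* Represent the fields as couplings to a vertex $\partial$ with $\theta_\partial=0$. Integration by parts, as in Aizenman and Simon (1980b), gives
$$
2m=2\sum_yJ_{xy}\langle\sin\theta_x\sin(\theta_x-\theta_y)\rangle=h-\sum_yJ_{xy}\langle\cos(2\theta_x-\theta_y)\rangle, \tag{15}
$$
where the sums include $\partial$. The last sum is nonnegative, so $2m\le h$.

For the other bound, we use the inequality of Monroe (1975) and Dunlop (1976). In a finite XY ferromagnet without field, any four vertices, with repetitions allowed, satisfy
$$
\langle s_a^{(1)}s_b^{(1)}s_c^{(2)}s_d^{(2)}\rangle\le\langle s_a^{(1)}s_b^{(1)}\rangle\langle s_c^{(2)}s_d^{(2)}\rangle .
$$
Let the spin at $\partial$ rotate freely, and take $(a,b,c,d)=(x,y,x,\partial)$. Averaging over a common rotation expresses this inequality in the original system as
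$$
\tfrac18\langle\cos(2\theta_x-\theta_y)\rangle\le\tfrac14\,m\,\langle\cos(\theta_x-\theta_y)\rangle .
$$
By (15), $h\le2m+2m\langle s_x\cdot X\rangle$. Finally, $\langle s_x\cdot X\rangle\le\langle|X|^2\rangle/2$ by (13). ∎

### A.5 Proofs of Theorems 1 and 2

Applying (4) in $\Lambda$ and passing to the limit gives $m_x\le\tanh(\beta\sum_yP_{xy}m_y)$. Taking the supremum over $x$ shows that $m_x\le M(\beta)$. This proves the upper bound in Theorem 2, and the absence of magnetization for $\beta\le1$.

For the lower bounds, take $0<m<1$ and put $\mu=m\sqrt\beta$. Define
$$
b(m)=\frac{\operatorname{artanh}m}{m}=\sum_{n\ge0}\frac{m^{2n}}{2n+1}.
$$
A balanced system with $t=0$ satisfies $r_x\tanh(r_x\mu)=\mu$. It therefore has $B<\beta$ whenever $\beta>b(m)$.

Suppose next that a balanced system has $B=\beta$, and choose $x$ with $r_x^2=\beta$. Then $\langle s_x\rangle=m$, $\langle X_x\rangle=\beta m$ and $\operatorname{Var}(X_x)\le\beta v$. Every chord of $\tanh$ with an endpoint at $h>0$ has slope at most $\min\{1,2/h\}$. Since $\operatorname{Cov}(s_x,X_x)=\operatorname{Cov}(\tanh X_x,X_x)$, inequality (4) gives
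$$
\{\beta-b(m)\}(1-m^2)\le v\min\{\beta,2/m\}. \tag{16}
$$
By Lemma 1, it suffices to check that $\beta>b(m)$ and that (16) is impossible.

*Theorem 1(i).* Take $\beta=1+6\varepsilon\le1.06$ and $\mu^2=6\varepsilon$. The series for $b$ gives $(1-m^2)b(m)\le1-2m^2/3$. Hence
$$
\{\beta-b(m)\}(1-m^2)\ge\beta-\mu^2-1+\tfrac23m^2=\frac{4\varepsilon}{\beta}>3.7\varepsilon .
$$
In particular, $\beta>b(m)$.

If $B=\beta$, Lemma 3(i) applies, with $\sinh^2\beta<1.62$ and $3\beta^3<3.6$. It gives $v\le2.22\varepsilon+0.27v$, so $\beta v<3.3\varepsilon$. This contradicts (16). Therefore $m_x(\beta)^2\ge6\varepsilon/\beta$ for every $x$.

*Theorem 1(ii).* Take $\beta>4(1+\varepsilon)$ and $\mu^2=2(1+\varepsilon)$. For every balanced system, Lemma 2 with $W=0$ gives
$$
B-\mu^2=\max_x(\Sigma_1)_{xx}\le B(1+\varepsilon)/\mu^2=B/2 .
$$
Thus $B\le4(1+\varepsilon)<\beta$, and Lemma 1 applies directly.

*Theorem 2.* Write $M=M(\beta)$. There is nothing to prove unless $M^2>200\varepsilon$, in which case $\beta>1$ and $\varepsilon<1/200$. Choose $m^2=M^2-100\varepsilon$, so that $m^2\ge M^2/2\ge100\varepsilon$.

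As a function of $m^2$, the function $b$ is convex, with derivative at least $1/\{3(1-m^2)\}$. Since $\beta=b(M)$,
$$
\{\beta-b(m)\}(1-m^2)\ge\frac{M^2-m^2}{3}>33\varepsilon. \tag{17}
$$
Suppose that a balanced system has $B=\beta$.

If $\beta\le2$, then $\beta\sqrt\varepsilon<1/4$, $\sinh^2\beta<13.2$ and $\mu^2\ge100\varepsilon$. By (3), $v\le13.44\varepsilon+0.132v$. Thus $\beta v<32\varepsilon$, contradicting (16) and (17).

If $\beta>2$, then $M>0.95$ and $m^2>0.45$. Lemma 2 with $W=0$ gives $v\le\varepsilon/m^2$. Thus $2v/m<7\varepsilon$, which is again a contradiction.

Lemma 1 now gives $m_x(\beta)^2\ge M^2-100\varepsilon$. ∎

### A.6 Proof of Theorem 3

The first inequality in (5) gives $\sup_xm_x\le(\beta/2)\sup_xm_x$. Hence $\beta_c\ge2$.

Set $\mu^2=2C_1\varepsilon$ and $\beta=2+13\mu^2$, and assume that $\varepsilon\le1/(26C_1)$. Then $\beta\le3$. In a balanced system, $\langle X_x^{(1)}\rangle=r_x^2\langle s_x^{(1)}\rangle$, so (5) gives
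$$
r_x^2\le2+\langle|X_x|^2\rangle. \tag{18}
$$

If $t=0$, then $|X_x|^2=r_x^2\mu^2$. Hence $B\le2/(1-\mu^2)<\beta$.

If $B=\beta$, Lemma 3(ii) gives $v\le(\mu^2+v)/2$. Hence $v\le\mu^2$ and $\langle|X_x|^2\rangle\le12\mu^2$. By (18), $B\le2+12\mu^2<\beta$, a contradiction.

Lemma 1 shows that $\inf_xm_x(\beta)>0$. Therefore $\beta_c\le2+26C_1\varepsilon$. ∎
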